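\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,times}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\F{\mathbb F}
\def\P{\mathbb P}\def\bA{\mathbb A}\def\G{\mathbb G}
\def\cF{\mathscr F}\def\cT{\mathscr T}\def\cL{\mathscr L}
\def\cH{\mathscr H}\def\cG{\mathscr G}\def\cY{\mathscr Y}
\def\Dw{\mathrm{Dw}}\def\GL{\mathrm{GL}}\def\Tr{\mathrm{Tr}}
\def\Res{\mathrm{Res}}\def\poly{\mathrm{poly}}
\def\ul{\underline}\def\ol{\overline}\def\ve{\varepsilon}

\begin{document}
\title{Computing special values of Dwork's $p$-adic hypergeometric functions below the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a large prime $p$, the known general methods need $p^{1/2+o(1)}$ operations to evaluate Dwork's $p$-adic hypergeometric function, even modulo $p$. We give a classical Las Vegas algorithm which, at any fixed precision $p^n$, needs $O(p^{1/2-\ve})$ operations for all primes outside a set of upper density $O(\ve)$. It applies to every rank and to all $p$-adic parameters. More generally it computes any coefficient of a product of powers of polynomials, and hence all multiple binomial sums and Hasse--Witt matrices.
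\end{abstract}

\section{Introduction}
For a prime $p$ and $\ul a=(a_1,\ldots,a_s)\in\Z_p^s$, put
\[
F_{\ul a}(t)=\sum_{j\ge0}\frac{(a_1)_j}{j!}\cdots\frac{(a_s)_j}{j!}\,t^j,
\qquad
\cF^\Dw_{\ul a}(t)=\frac{F_{\ul a}(t)}{F_{\ul a'}(t^p)} .
\]
Here $(a)_j=a(a+1)\cdots(a+j-1)$, and $a'\in\Z_p$ is defined by $pa'-a\in\{0,\ldots,p-1\}$. We write $a^{(i)}$ for the $i$-th iterate of $a\mapsto a'$, and $f_{<m}$ for the part of a series $f$ of degree less than $m$. Dwork \cite{Dw} proved that $\cF^\Dw_{\ul a}$ continues analytically to every $\alpha\in\ol\Z_p$ such that
\begin{equation}\label{ord}
F_{\ul a^{(i)}}(t)_{<p}\big|_{t=\alpha}\ \text{is a unit for all } i\ge0 .
\end{equation}

The cost of computing $\cF^\Dw_{\ul a}(\alpha)$ modulo $p^n$ depends on $n$ and on $p$. Asakura \cite{As} treated the dependence on $n$. For $s=2$, rational parameters and fixed $p$ he obtained the bound $O(n^4(\log n)^3)$, and he asked for an extension to $s\ge3$. For the dependence on the precision see also \cite{CMTV}.

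This paper treats the dependence on $p$, where the difficulty is already present for $n=1$. One has to sum about $p$ terms which satisfy a linear recurrence. The baby-step giant-step method of the Chudnovskys \cite{CC}, refined by Bostan, Gaudry and Schost \cite{BGS}, does this in time $p^{1/2+o(1)}$. The same exponent governs Cartier--Manin matrices \cite{BGS}, Frobenius matrices \cite{H1,H2} and coefficients of algebraic series \cite{BCCD}. Faster methods are known in special situations. Traces of Frobenius are accessible in time polynomial in $\log p$ for curves of fixed genus \cite{Sch,Pi}, for modular forms \cite{EC} and for fixed surfaces \cite{RSV}. Isogenies give access to the Frobenius of an abelian variety \cite{Ro}. Recently Tal \cite{Tal} found \emph{quantum} algorithms below the square root for factorials modulo $p$ and $p^2$, when $p-1$ has a divisor of suitable size. That paper is the closest to ours, and the use of such a divisor goes back to it.

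We show that a classical computer passes the barrier, for a far larger class of quantities and at any fixed precision. An \emph{algorithm} is always a Las Vegas algorithm: its output is correct, and \emph{time} means the expected number of bit operations.

\medskip
\noindent{\bf Main result}. {\it For every $B\ge1$ there are a constant $C$ and an algorithm with the following property. The input consists of a prime $p$, a divisor $N\ge2$ of $p-1$, polynomials $f_1,\ldots,f_r\in(\Z/p^n)[x_1,\ldots,x_d]$ with $d,r,n,\deg f_i\le B$, and integers $0\le k_i,e_l<p^L$. The output is the coefficient of $x_1^{e_1}\cdots x_d^{e_d}$ in
\[
f_1^{k_1}\cdots f_r^{k_r},
\]
and the time is $O(L^C\,\cT)$, where}
\[
\cT=(N\log p)^C+(p/N)^{1/2}(\log p)^C .
\]

\begin{cor}\label{cor-Dw}
Let $s,n\le B$ and let $N\ge2$ divide $p-1$. For every $\ul a\in\Z_p^s$ and every $\alpha\in\ol\Z_p$ of degree at most $B$ over $\Q_p$ which satisfies \eqref{ord}, the value $\cF^\Dw_{\ul a}(\alpha)$ modulo $p^n$ can be computed in time $O(\cT)$.
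\end{cor}

\begin{cor}\label{cor-dens}
Fix $B$ and $L$, and let $\ve>0$ be small. For all primes outside a set of upper relative density $O_B(\ve)$, the computations in the Main result and in Corollary \ref{cor-Dw} take time $O(p^{1/2-\ve})$. This includes the search for $N$.
\end{cor}

The Main result gives the same saving, modulo $p^n$, for the following.
\begin{itemize}
\item The terms of index $p^{O(1)}$ of the diagonal of a fixed rational function (by Lemma \ref{power}). By \cite{BLS} this covers all multiple binomial sums, for example the Ap\'ery numbers.
\item The Hasse--Witt matrix of a hypersurface $f=0$ of bounded degree and dimension, whose entries are coefficients of $f^{p-1}$.
\item The factorials $M!$ with $M<p$, through $M!=\binom{M}{\lfloor M/2\rfloor}\lfloor M/2\rfloor!\,\lceil M/2\rceil!$.
\end{itemize}

The idea is as follows. All these quantities reduce to sums of multiplicative characters whose orders may be as large as $p-1$. Methods of Schoof type reach only characters of small order, so they do not apply directly. Put $m=(p-1)/N$, and place the required sum in a sequence $c_j$ by letting one character vary. We multiply $c_j$ by the $n$-th power of a Jacobi sum which is a unit for $0\le j\le m$ and is divisible by $p$ otherwise. Modulo $p^n$, the generating function of the product is then a polynomial of degree only $m$. Its \emph{values} are character sums with one character of large order fewer, so they can be computed by induction. Its \emph{coefficients} satisfy a recurrence of bounded order. Hence a bounded number of values determines it, and the baby-step giant-step method is needed only over a range of length $m$. The algorithm is given in \S\ref{alg}.

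The induction starts from sums of characters of order dividing $N$, which must be computed in time $(N\log p)^{O(1)}$. We know no reference which covers all dimensions uniformly in $N$, so we prove this in \S\ref{cov} and \S\ref{et}. There we follow the strategy of Edixhoven and Couveignes \cite{EC}, which combines complex approximation with a height bound. For related work on coverings of the line see \cite{Ja,KMSSV}.

The result has two limitations. It gives no gain when $p-1$ has no divisor of suitable size, for instance when $(p-1)/2$ is prime. Also, $C$ is large and grows with $n$, so the algorithm is of theoretical interest and does not replace that of \cite{As} at high precision. It would be very interesting to remove the condition on $p-1$.

\medskip
\noindent{\it Conventions}. \emph{Bounded} means bounded in terms of $B$, and $C$ may increase from line to line. We put $R=\Z/p^n$.

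\section{Dwork's $p$-adic hypergeometric functions and character sums}
\subsection{Special values as coefficients}
\begin{thm}[Dwork \cite{Dw}, see {\cite[\S2.2]{As}}]\label{Dwork}
If $\alpha$ satisfies \eqref{ord}, then the denominator below is a unit and
\[
\cF^\Dw_{\ul a}(\alpha)\equiv
\frac{F_{\ul a}(t)_{<p^n}|_{t=\alpha}}{F_{\ul a'}(t)_{<p^{n-1}}|_{t=\alpha^p}}\pmod{p^n}.
\]
\end{thm}

\begin{lem}\label{power}
Let $f\in\Z_p[x_1,\ldots,x_d]$ have constant term $1$. If $k,a\in\Z_p$ and $k\equiv a$ mod $p^{n+t}$, then $f^k$ and $f^a$ agree modulo $p^n$ in all degrees less than $p^t$.
\end{lem}
\begin{proof}
We have $f^{p^{n+t}}\equiv f(x^{p^{t+1}})^{p^{n-1}}$ mod $p^n$.
\end{proof}

\begin{proof}[Proof that the Main result implies Corollary \ref{cor-Dw}]
By Theorem \ref{Dwork} it suffices to compute $\sum_{j\le M}A_j\beta^j$. Here $M<p^n$, the $A_j$ are the coefficients of $F_{\ul a}$ for an arbitrary $\ul a$, and $\beta$ is a root of a given monic $\mu\in\Z_p[X]$ of degree $\delta\le B$. Write $X^j\equiv\sum_{i<\delta}b_{ij}X^i$ mod $\mu$. Then $\sum_jb_{ij}y^j=q_i(y)/\mu^*(y)$, where $\mu^*(y)=y^\delta\mu(1/y)$ and $\deg q_i<\delta$. Choose $0\le k_l<p^{2n}$ with $k_l\equiv-a_l$ mod $p^{2n}$, and put $K=p^{2n}-1$. By Lemma \ref{power}, $\sum_{j\le M}A_jb_{ij}$ is congruent modulo $p^n$ to the coefficient of $(x_1\cdots x_s)^{k_s}z^M$ in
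\[
(x_1\cdots x_s-z)^{k_s}\,(1-z)^K\,q_i(x_s)\,\mu^*(x_s)^K\prod_{l<s}(1-x_l)^{k_l}.\qedhere
\]
\end{proof}

\subsection{Coefficients as character sums}
Let $\omega:\F_p^\times\to\Z_p^\times$ be the Teichm\"uller character. We put $\omega(0)^k=0$ for every $k\in\Z$. For $f=(f_1,\ldots,f_r)\in\F_p[x_1,\ldots,x_d]^r$ and $k\in\Z^r$, define
\[
S(f,k)=\sum_{x\in(\F_p^\times)^d}\ \prod_{i=1}^r\omega(f_i(x))^{k_i}\in\Z_p .
\]
This depends only on $k$ modulo $p-1$.

\begin{thm}\label{sums}
Let $d,r,n,\deg f_i\le B$ and let $N\ge2$ divide $p-1$. For every $k$, the sum $S(f,k)$ modulo $p^n$ can be computed in time $O(\cT)$.
\end{thm}
The proof is given in \S\ref{comp}.

\begin{proof}[Proof that Theorem \ref{sums} implies the Main result]
Suppose first that all $k_i<np$, and put $G=\prod f_i^{k_i}$. If $p$ is bounded we expand $G$, so let $p$ be large. Only boundedly many integers $e_l'\equiv e_l$ mod $(p-1)$ lie in $[0,\deg G]$, and they are distinct modulo $p$. We may assume that $e_l$ is one of them. Put $\theta_l=x_l\,\partial/\partial x_l$ and
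\[
\Theta=\prod_l\prod_{e'_l\ne e_l}\frac{\theta_l-e_l'}{e_l-e'_l}.
\]
Then the required coefficient is $(p-1)^{-d}\sum_x x^{-e}(\Theta G)(x)$, where $x$ runs over $\omega(\F_p^\times)^d$. The summand is a combination of boundedly many terms $x^a\prod f_i^{k_i'}$ with $k'_i\ge0$. We expand the factors with $k_i'<n$ into monomials. For $k\ge n$ we use
\[
y^k\equiv\sum_{i<n}\binom ki\omega(y)^{k-i}(y-\omega(y))^i\pmod{p^n}\qquad(y\in\Z_p)
\]
with $y=f_i(x)$, and again expand the remaining powers of $f_i$ into monomials. Since $x_l=\omega(x_l)$, the result is a combination of boundedly many sums $S$ for the tuple $(f_1,\ldots,f_r,x_1,\ldots,x_d)$ or a subtuple.

For general $k$ we use the usual recursion on digits (cf.\ \cite{H2,RZ}). Write $k_i=pk_i'+\rho_i$ with $0\le\rho_i<p$. As $f^p\equiv f(x^p)$ mod $p$, we have
\[
f^{pk'}\equiv\sum_{a<n}c_a(k')f^{pa}f(x^p)^{k'-a}\pmod{p^n},\qquad
c_a(k')=\sum_{a\le b<n}(-1)^{b-a}\binom{k'}b\binom ba ,
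\]
where $c_a(k')=0$ for $a>k'$. Hence, with $[x^e]$ denoting the coefficient of $x^e$,
\[
[x^e]\prod_if_i^{k_i}=\sum_{a,e'}\Big(\prod_ic_{a_i}(k'_i)\Big)\cdot
[x^{e-pe'}]\prod_if_i^{\rho_i+pa_i}\cdot[x^{e'}]\prod_if_i^{k'_i-a_i}.
\]
The middle factor has been treated above, and it vanishes unless $e'=e/p+O(1)$. After $t$ steps, all the pairs which occur are within a bounded distance of $(k,e)/p^t$. So there are boundedly many of them at each step, and after $L$ steps the exponents are zero.
\end{proof}

\section{Coverings of the projective line}\label{cov}
\subsection{Setting}
Fix integers $\nu\ge5$ and $b\ge1$. Let $\ell$ be a prime, and put
\[
D=|\GL_b(\F_\ell)|,\qquad M=D^\nu,\qquad \kappa=2\nu D^2+1 .
\]
We assume that $p>M$ and that $p$ is large in terms of $\nu$. In this section and in \S\ref{box}, $\poly$ denotes a quantity bounded by a fixed power of $\ell\log p$.

Let $k$ be $\ol\Q$ or $\ol\F_p$. Let $P\in k[x]$ be monic and squarefree of degree $\nu$ with $P(0)\ne0$, and put $U=\bA^1\setminus\{P=0\}$. An \emph{admissible covering} is a connected Galois covering $Y\to\P^1$, together with a point $o$ above $0$, such that
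\begin{enumerate}
\item[(i)] it is \'etale over $U$,
\item[(ii)] its group is isomorphic to a subgroup of $\GL_b(\F_\ell)$,
\item[(iii)] $Y$ has genus $g\ge2$.
\end{enumerate}
Such a covering is tame, and $g\le\nu D$. The group $\pi_1(U(\C))$ is free of rank $\nu$, so there are at most $M$ admissible coverings over $\ol\Q$. Expansion at $o$ embeds $k(Y)$ in $k((x))$. For $k=\ol\F_p$ we say that $Y$ is \emph{defined over} $\F_p$ if $k(Y)=k(x,y)$ with $y\in\F_p[[x]]$.

\begin{thm}\label{covers}
Let $P\in\F_p[x]$. In time $\poly$ one can list the admissible coverings which are defined over $\F_p$. Each is given by the minimal polynomial $F(x,y)\in\F_p[x,y]$ of a generator $y\in\F_p[[x]]$ which is integral over $\F_p[x]$.
\end{thm}
The proof occupies the rest of this section.

\subsection{$H^0(Y,\Omega^1)$}
For a differential $\eta=\sum_ia_ix^idx$ at $o$, put $\jmath(\eta)=(a_0,\ldots,a_{\kappa-1})$. Let
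\[
V(Y)=\jmath\big(H^0(Y,\Omega^1)\big)\subset k^\kappa .
\]
\begin{lem}\label{jets}
\begin{enumerate}
\item[$(1)$] For $\eta\in H^0(Y,\Omega^1)$, the function $y=P\eta/dx$ is integral over $k[x]$, and $y/x^\nu$ is regular above $\infty$.
\item[$(2)$] These functions generate $k(Y)$ over $k(x)$.
\item[$(3)$] $\dim V(Y)=g$, and $V(Y)$ determines $Y$ among the admissible coverings.
\end{enumerate}
\end{lem}
\begin{proof}
(1) holds because $dx/P$ has no zeros above $\bA^1$, and has a zero of order $(\nu-1)e-1$ at a point of ramification index $e$ above $\infty$.

(2) Let $Y'$ be the curve whose function field they generate. Every holomorphic form on $Y$ comes from $Y'$, so $Y'$ has genus $g\ge2$. By the Hurwitz formula $Y'=Y$.

(3) Let $y_1,y_2$ be such functions on admissible coverings $Y_1,Y_2$. On the compositum, $y_1-y_2$ has at most $\nu D^2$ poles. So $y_1\equiv y_2$ mod $x^\kappa$ implies $y_1=y_2$. Now apply (2).
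\end{proof}

We lift the given $P\in\F_p[x]$ to
\begin{equation}\label{lift}
P=x^\nu-p^{2\nu}+\sum_{i<\nu}c_ix^i\in\Z[x],\qquad0\le c_i<p .
\end{equation}
In the coordinate $z=x/p^2$ its roots lie within $O(1/p)$ of the $\nu$-th roots of unity. Thus the complex geometry is essentially independent of the input. We fix $\ol\Q\subset\C$, and put $\|\eta\|^2=i\int\eta\wedge\ol\eta$.

\subsection{Height of $V(Y)$}
We use two known results.
\begin{itemize}
\item (Dwork--Robba \cite[Theorem 3.1]{DR}) Let $q$ be a prime. Suppose that an algebraic equation of degree at most $D$ has a full set of distinct analytic germs of solutions at every point of an open $q$-adic disc. Then the germs at the center converge on the concentric disc whose radius is smaller by the factor $c_q$. Here $c_q=1$ for $q>D$, and $c_q=Dq^{1/(q-1)}\le D^2$ for $q\le D$.
\item (Bost, see \cite[Appendix]{GR}) The stable Faltings height of an abelian variety of dimension $g$ satisfies $h_F\ge-cg$ with an absolute constant $c$.
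\end{itemize}

\begin{lem}\label{height}
Let $Y$ be an admissible covering over $\ol\Q$, with $P$ as in \eqref{lift}. The Pl\"ucker point of $V(Y)$ has degree at most $M$ and logarithmic height at most $\poly$. Moreover $|\jmath(\eta)|\ge e^{-\poly}\|\eta\|$ for all $\eta\in H^0(Y(\C),\Omega^1)$.
\end{lem}
\begin{proof}
The conjugates of $Y$ are admissible, which bounds the degree. Let $K$ be a number field over which $(Y,o)$ is defined and has a stable model $\cY$. The lattice $H^0(\cY,\omega_{\cY/O_K})$ and the $L^2$-norms define a norm on $H^0(Y,\Omega^1)$ at every place $v$. Give $K^\kappa$ its standard norms, and put $w_v=[K_v:\Q_v]/[K:\Q]$. By the definitions of the two heights,
\begin{equation}\label{hh}
\sum_vw_v\log\|{\textstyle\bigwedge^g}\jmath\|_v=h(V(Y))+h_F(\mathrm{Jac}\,Y).
\end{equation}

At an infinite place the covering is trivial over $|x|<1$. Hence $\|\jmath\|_v\le\sqrt\kappa$.

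Let $v$ lie above $q$. The roots of $P$ are integral, so none of them lies in $|x|_v<|P(0)|_v$. By Dwork--Robba the covering has an analytic section through $o$ over the open disc of radius $\rho_v=|P(0)|_v/c_q$. Its image is an open disc in $Y$. As $g\ge2$, it lies in the formal fiber of a closed point of $\cY$. This fiber is an open disc or an open annulus \cite{BL}. On it an integral form $\eta$ is $h\,dt$ with $|t|<1$, respectively $h\,dt/t$, where $|h|\le1$. In both cases the expansion in $x$ satisfies $|a_i|_v\le\rho_v^{-i-1}$. Hence $\|\jmath\|_v\le\rho_v^{-\kappa}$.

We have $\sum_vw_v\log(1/\rho_v)\le\log|P(0)|+2D\log D$. So the positive terms on the left of \eqref{hh} add up to at most $\poly$. Bost's inequality now gives $h(V(Y))\le\poly$. It also shows that the left side of \eqref{hh} is at least $-cg$. The infinite places at which $(Y,o)$ becomes the given complex covering have total weight at least $1/M$. Therefore $\|\bigwedge^g\jmath\|\ge e^{-\poly}$ at such a place. All singular values of $\jmath$ are at most $\sqrt\kappa$, so the smallest is at least $e^{-\poly}$.
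\end{proof}

\subsection{Complex approximation}
Let $\Sigma$ consist of $\infty$ and the $\nu$-th roots of unity on the $z$-sphere. For a disc $E$, let $\lambda E$ be the concentric disc with $\lambda$ times the radius. We choose the following once and for all.
\begin{itemize}
\item Finitely many small discs $E_a$ with distinct centers, which include $0$ and the points of $\Sigma$. The discs $E'_a=\frac12E_a$ cover the sphere, and $3E_a$ meets $\Sigma$ at most in its center.
\item For $a\ne a'$, finitely many discs $W\subset\frac34E_a\cap\frac34E_{a'}$ with $3W\cap\Sigma=\emptyset$, such that the $\frac12W$ cover the closure of $E'_a\cap E'_{a'}$.
\end{itemize}
For the given $P$ we move the center of each $E_a$ at a root of unity to the nearby root of $P$. The sets $E_a'$ and $W$ are left unchanged.

The components $Z_i$ of the preimages of the $E_a$ in $Y$ are $O(D)$ discs $|z_i|<1$. Here $z_i$ is a root of an affine coordinate of $E_a$, and it extends to $|z_i|<2^{1/D}$. Let $Z_i'\subset Z_i$ be the part above $E'_a$. Let $\cH$ be the Hilbert space of tuples $\eta=(\eta_i)$ of square-integrable holomorphic $1$-forms on the $Z_i$. Define $\jmath(\eta)$ by the chart centered at $o$, and put
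\[
Q(\eta)=\sum\|\eta_i-\eta_{i'}\|^2_{\widetilde W}.
\]
The sum runs over the chosen discs $W$ and their lifts $\widetilde W\subset Z_i\cap Z_{i'}$.

\begin{lem}\label{stab}
For every $\eta\in\cH$, the distance from $\jmath(\eta)$ to $V(Y)\otimes\C$ is at most $e^{\poly}Q(\eta)^{1/2}$.
\end{lem}
\begin{proof}
Call a quantity \emph{small} if it is at most $e^\poly Q(\eta)^{1/2}$. Let $F_i$ be a primitive of $\eta_i$. On each component of $Z_i'\cap Z'_{i'}$ the form $\eta_i-\eta_{i'}$ is uniformly small. So $F_i-F_{i'}$ differs there from a constant $c_{ii'}$ by a small function. The cocycle conditions on these constants form a linear system of size $O(D)$ with coefficients $0,\pm1$, and they hold up to a small error. By Cramer's rule a small change makes them hold exactly.

Let $(\chi_i)$ be a partition of unity subordinate to $(Z_i')$, obtained from a fixed one on the sphere. The forms
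\[
\xi=d\Big(F_i-\sum_{i'}\chi_{i'}(F_i-F_{i'}-c_{ii'})\Big)\quad\text{on }Z_i'
\]
glue to a closed smooth form on $Y$, and $\xi-\eta_i$ has small norm on $Z_i'$. Write $\xi=\xi_1+\ol{\xi_2}+du$ with $\xi_1,\xi_2$ holomorphic. The $(0,1)$-part $\ol{\xi_2}+\ol\partial u$ of $\xi$ is small, and its two terms are orthogonal. Also $\|\partial u\|=\|\ol\partial u\|$. Hence $\xi_1-\eta_i$ has small norm on $Z'_i$. Cauchy's inequalities at $o$ finish the proof.
\end{proof}

\begin{lem}\label{approx}
Given the monodromy of $Y$, one can compute in time $\poly$ the reduced echelon basis of $V(Y)$, exactly, over the number field $K_Y$ generated by its entries.
\end{lem}
\begin{proof}
Let $A$ be a precision parameter. Let $\cH_T\subset\cH$ be spanned by the orthogonal vectors $z_i^tdz_i$ with $t<T$. The forms on $Y$ extend to $|z_i|<2^{1/D}$. So we can choose $T\ge\kappa$, polynomial in $A$ and $D$, such that each $\xi\in H^0(Y,\Omega^1)$ of norm $1$ has a truncation $\eta\in\cH_T$ with
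\[
\jmath(\eta)=\jmath(\xi),\qquad\|\eta\|=O(1),\qquad Q(\eta)\le2^{-8A}.
\]
The monodromy gives the incidences of the $Z_i$ and the branches of the $z_i$. An entry of the matrix of $Q$ on $\cH_T$ is a sum of integrals over discs $W$ of products of two binomial series which converge on $2W$. It can therefore be computed in time polynomial in $T$, $D$, $\log p$ and the number of digits.

Consider the Hermitian form on linear forms $\lambda$ on $\C^\kappa$ given by
\[
\Pi(\lambda)=\max_{0\ne\eta\in\cH_T}\frac{|\lambda(\jmath(\eta))|^2}{\|\eta\|^2+2^{8A}Q(\eta)} .
\]
Its matrix is obtained by inverting that of $1+2^{8A}Q$. The following bounds hold with $\poly$ independent of $A$. Everywhere $\Pi\le e^\poly$. On the annihilator $V^0$ of $V(Y)$ we have $\Pi\le e^\poly2^{-8A}$, by Lemma \ref{stab}. On the orthogonal complement of $V^0$ we have $\Pi\ge e^{-\poly}$, by Lemma \ref{height} and the choice of $T$. So $\Pi$ is within $e^\poly2^{-4A}$ of a form with kernel $V^0$ whose other eigenvalues are at least $e^{-\poly}$. It follows that $\Pi(\Pi+2^{-A})^{-1}$ is within $e^\poly2^{-A}$ of the orthogonal projector with kernel $V^0$.

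By Lemma \ref{height} and Liouville's inequality, the non-zero Pl\"ucker coordinates of $V(Y)$, normalized to a unit vector, have size at least $e^{-\poly}$. Hence we can identify the pivot columns, and approximate the echelon basis to any polynomial number of digits. Its entries have height at most $\poly$ and lie in one field of degree at most $M$. The algorithm of Kannan, Lenstra and Lov\'asz \cite{KLL} recovers their minimal polynomials. Factorization over number fields then expresses them in a primitive element of $K_Y$.
\end{proof}

\subsection{Proof of Theorem \ref{covers}}
We run through the $M$ homomorphisms $\pi_1(U(\C),0)\to\GL_b(\F_\ell)$, keep those whose covering $Y$ has genus at least $2$, and apply Lemma \ref{approx}. We find all embeddings $K_Y\to\Q_p$ by $p$-adic factorization \cite{CG}. For each of them we compute the reduction modulo $p$ of $(V(Y)\otimes\Q_p)\cap\Z_p^\kappa$. Polynomial $p$-adic precision suffices for this, by Lemma \ref{height}.

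We claim that the spaces so obtained are exactly the $V(\ol Y)$, for the admissible coverings $\ol Y$ defined over $\F_p$. Fix an embedding $\ol\Q\to\ol\Q_p$. The divisor $\{P=0\}\cup\{\infty\}$ is \'etale over $\Z_p$, and $p\nmid D$. By Grothendieck's specialization theorem \cite[XIII]{SGA1}, every admissible $Y$ has good reduction. Moreover $Y\mapsto\ol Y$ is a bijection onto the admissible coverings over $\ol\F_p$, compatible with the decomposition group. The integral differentials on $Y$ expand integrally at $o$ and reduce onto $H^0(\ol Y,\Omega^1)$. Since $\dim V(\ol Y)=g$, the reduction of $V(Y)$ is $V(\ol Y)$. By Lemma \ref{jets} (3), $\ol Y$ is defined over $\F_p$ if and only if $V(Y)$ is defined over $\Q_p$. This proves the claim.

Finally choose a random $\F_p$-rational element of $V(\ol Y)$. It gives a function $y\in\F_p[[x]]$ as in Lemma \ref{jets}, known modulo $x^\kappa$. The non-generators lie in fewer than $D$ proper subspaces, so $y$ generates with probability at least $1/2$. By Lemma \ref{jets} (1) its minimal polynomial has degree at most $\nu D$ in $x$. A polynomial in $x$ and $y$ of bidegree at most $(\nu D,D)$ has fewer than $\kappa$ poles on $\ol Y$, so it is zero if it vanishes modulo $x^\kappa$. We thus find the minimal polynomial by linear algebra, and accept it if its degree in $y$ is that of the covering. \qed

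\section{\'Etale cohomology and characters of small order}\label{et}
\subsection{Summation of a trace function from its values}\label{box}
We write $\varphi_x$ for the arithmetic Frobenius at a rational point $x$.

\begin{prop}\label{blackbox}
Fix $\nu$ and $k$. Let $\ell\ne p$ be an odd prime, let $0\ne P\in\F_p[x]$ have degree at most $\nu$, and put $U=\bA^1\setminus\{P=0\}$. Suppose that $w:U(\F_p)\to\F_\ell$ has the form
\[
w(x)=\Tr\,\rho_+(\varphi_x)-\Tr\,\rho_-(\varphi_x)
\]
for continuous representations $\rho_\pm$ of $\pi_1(U)$ over $\F_\ell$ of dimension at most $k$, which need not be known. Then $\sum_xw(x)$ can be computed in time $\poly$, with $\poly$ evaluations of $w$.
\end{prop}
\begin{proof}
If $p$ is below a suitable fixed power of $\ell$, we add up all the values. Otherwise we remove a few points, whose values are added separately, and translate. So we may assume that $P$ is monic and squarefree of degree $\nu\ge5$, with $P(0)\ne0$. Apply Theorem \ref{covers} with $b=k(\nu+1)+1$.

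Let $F(x,y)$ be in the list, and let $\Gamma$ be the group of the covering. The element $\varphi_0$ acts on $\Gamma$ with some order $t_0\le M$. Put $t=t_0|\GL_k(\F_\ell)|$. Then $\F_{p^t}(x,y)$ is Galois over $\F_p(x)$, with group $\cG=\Gamma\rtimes\Z/t$. We find $t_0$ and $\cG$ in time $\poly$ by factoring $F$ over the fields $\F_{p^i}(x,y)$, using \cite{Ch}. If the discriminant of $F$ does not vanish at $x\in U(\F_p)$, we find the class of $\varphi_x$ by testing each element of $\cG$ modulo a prime above $x$.

The group $\cG$ has $\nu+1$ generators, so we can list all $\rho:\cG\to\GL_{k'}(\F_\ell)$ with $0\le k'\le k$. We \emph{keep} $\rho$ if the space of cocycles $Z^1(\Gamma,\rho)$ has dimension $\nu k'$. Write $\ol U=U\otimes\ol\F_p$. The prime-to-$p$ quotient of $\pi_1(\ol U)$ is free on $\nu$ generators, and $p\nmid D$. Hence $Z^1(\pi_1(\ol U),\rho)$ always has dimension $\nu k'$, and it equals $Z^1(\Gamma,\rho)$ when $\rho$ is kept. Let $\varphi\in\cG$ be any lift of Frobenius. Apply Grothendieck's trace formula to the dual of $\rho$, and then Poincar\'e duality. For a kept $\rho$ this gives
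\begin{align}
\sum_{x\in U(\F_p)}\Tr\,\rho(\varphi_x)
&=p\big(\Tr(\varphi\mid H^0(\ol U,\rho))-\Tr(\varphi\mid H^1(\ol U,\rho))\big)\notag\\
&=p\big(\Tr\,\rho(\varphi)-\Tr(\varphi\mid Z^1(\Gamma,\rho))\big).\label{trace}
\end{align}
The last expression is computed by linear algebra.

Each of $\rho_\pm$ is kept for some covering. Indeed, let $\rho$ be one of them, and let $\chi$ be the quadratic character of $\sqrt P$. Let $\pi_1(\ol U)$ act on $\rho\oplus Z^1(\pi_1(\ol U),\rho)\oplus\F_\ell$ by
\[
\gamma(v,c,a)=(\gamma v+c(\gamma),\,c,\,\chi(\gamma)a).
\]
This space has dimension at most $b$, and the kernel of the action is normal in $\pi_1(U)$. The corresponding covering dominates $y^2=P(x)$, so it is admissible. It is defined over $\F_p$. By construction $\rho$ factors through $\cG$, and all its cocycles factor through $\Gamma$.

We now have $\poly$ pairs of kept representations. Each pair defines a function $w'$ whose sum is known by \eqref{trace}, and one of these functions is $w$. Suppose that $w'\ne w$. Then $w-w'$ comes from a class function on a Galois group of order $\poly$, and it is non-zero on some class in the Frobenius coset. The covering is tame, so its genus is at most $\poly$. By Weil's bound, in the form of the Chebotarev theorem, this class contains $\varphi_x$ for at least $p/\poly$ points $x$, as $p$ exceeds a large power of $\ell$.

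We evaluate $w$ at random points, avoiding the zeros of the discriminants, and discard every pair which gives a different value. We stop when all remaining pairs have the same sum. This sum is correct, and the expected number of evaluations is at most $\poly$.
\end{proof}

\subsection{Characters of order dividing $N$}
\begin{thm}\label{small}
In the situation of Theorem \ref{sums}, suppose that every $k_i$ is a multiple of $m=(p-1)/N$. Then $S(f,k)$ modulo $p^n$ can be computed in time $(N\log p)^{O(1)}$.
\end{thm}
\begin{proof}
We may assume that $p$ is large. Let $\ell\ne p$ be a prime with $\ell\equiv1$ mod $2N$. Let $\chi_i:\F_p^\times\to\F_\ell^\times$ be characters of order dividing $N$, extended by zero. We first show by induction on $d$ that
\begin{equation}\label{modl}
\sum_{x\in(\F_p^\times)^d}\prod_i\chi_i(f_i(x))\in\F_\ell
\end{equation}
can be computed in time $(\ell\log p)^{O(1)}$. The case $d=0$ is clear. For $d\geq1$, let $w(x_1)$ be the sum over $x_2,\ldots,x_d$. It can be evaluated by the induction hypothesis.

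Let $c\in\bA^e$ denote the coefficients of the $f_i$. Put
\[
X=\{(c,x)\in\bA^e\times\G_m^d\mid f_1\cdots f_r(x)\ne0\},\qquad
\pi:X\to\bA^e\times\G_m,\quad(c,x)\mapsto(c,x_1).
\]
By the trace formula, $w$ is the reduction modulo $\ell$ of the alternating sum of the trace functions of the $R^i\pi_!\cL$, restricted to the line of the given $c$. Here $\cL$ is a tensor product of Kummer $\Q_\ell$-sheaves, lisse on $X\otimes\Z[\zeta_N,1/N\ell]$. The ranks of the $R^i\pi_!\cL$ are bounded independently of the characters \cite[Theorem 12]{K2}.

Proposition \ref{strat} gives a stratification, independent of $N$ and $\ell$, along which these sheaves are lisse. Fix finitely many polynomials $\Theta_\beta\in\Z[c,x_1]$ such that each stratum is a Boolean combination of their zero sets. For the given $c$, let $P$ be the product of $x_1$ and of those $\Theta_\beta(c,x_1)\in\F_p[x_1]$ which are non-zero. Then $U=\bA^1\setminus\{P=0\}$ maps into a single stratum, so the sheaves are lisse on $U$. We choose stable lattices, reduce them modulo $\ell$, and dualize to pass to the arithmetic Frobenius. This puts $w|_{U(\F_p)}$ in the form required by Proposition \ref{blackbox}. The remaining points are added separately, and the claim follows.

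Choose $\zeta\in\F_p^\times$ of order $N$. Let $n_a$ be the number of $x\in(\F_p^\times)^d$ such that all $f_i(x)\ne0$ and $\prod f_i(x)^{k_i}=\zeta^a$. Then $S(f,k)=\sum_{a\in\Z/N}n_a\omega(\zeta)^a$. The discrete Fourier transform of $(n_a)$ modulo $\ell$ consists of $N$ sums \eqref{modl}, so we can compute every $n_a$ modulo $\ell$. By the quantitative form of Linnik's theorem \cite[Corollary 18.8]{IK}, the primes $\ell\equiv1$ mod $2N$, $\ell\ne p$, up to $(N\log p)^{O(1)}$ have product greater than $p^d$. They determine the $n_a$.
\end{proof}

\section{Computing character sums of arbitrary order}\label{comp}
In this section we prove Theorem \ref{sums}. We may assume that $p$ is large, in particular $p>n$, and that no $f_i$ is zero.

\subsection{Recurrences modulo $p^n$}
Let $a\in\Z^d$ be bounded, and consider the sequence
\begin{equation}\label{tj}
t_j=\sum_{x\in(\F_p^\times)^d}\omega\big(f_1(x)x^{-a}\big)^j\prod_i\omega(f_i(x))^{k_i}\in R,\qquad0\le j<p .
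\end{equation}

\begin{lem}\label{rec}
In time $(\log p)^{O(1)}$ one can find polynomials $Q_0,\ldots,Q_\rho\in R[j]$ of bounded degree, with $\rho\ge1$ bounded and $Q_\rho\not\equiv0$ mod $p$, such that $\sum_iQ_i(j)t_{j+i}=0$ for $0\le j<p-\rho$.
\end{lem}
\begin{proof}
Lift the $f_i$ to $\Z[x]$, and take $p-1\le k_i<2p-2$. For $y\in\Z_p$ and $k\ge n$ we have
\[
\omega(y)^k\equiv y^k\sum_{i<n}\binom{k/(1-p)}{i}(y^{p-1}-1)^i\pmod{p^n}.
\]
Insert this in \eqref{tj}. We obtain the sum over $\omega(\F_p^\times)^d$ of a Laurent polynomial of degree $O(p)$. This is $(p-1)^d$ times the sum of its coefficients at the boundedly many exponents divisible by $p-1$. Hence $t_j$ is the reduction of
\[
\tilde t_j=\Res\sum_\sigma G_\sigma(j,x),\qquad G_\sigma=q_\sigma(j)\,\Phi_\sigma(x)\,(f_1x^{-a})^j .
\]
Here $\Res$ is the coefficient of $(x_1\cdots x_d)^{-1}$ and $\sigma$ runs over a bounded set. The $q_\sigma\in\Z_{(p)}[j]$ have bounded degree, and $\Phi_\sigma$ is a product of powers of the $x_l$ and the $f_i$ with exponents $O(p)$. The formula defines $\tilde t_j$ for all $j\ge0$.

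We apply creative telescoping over $\Q$, in the form of \cite{Ze,We}. Let $E$ be the shift $j\mapsto j+1$. Applied to $G_\sigma$, an operator $j^uE^v\partial_x^c$ with $u+v+|c|\le\mu$ gives $\Phi_\sigma(f_1x^{-a})^j$ times a fraction. This fraction has a common denominator independent of $(u,v,c)$, and a numerator of degree $O(\mu)$ in $(j,x)$. There are $\gg\mu^{d+2}$ such operators, and the tuples of numerators lie in a space of dimension $O(\mu^{d+1})$. So for a bounded $\mu$ there is a non-zero operator $\sum_cL_c(j,E)\partial_x^c$ which kills every $G_\sigma$. We find it by solving a linear system of bounded size whose entries have $O(\log p)$ bits.

Take $c$ minimal for the componentwise order with $L_c\ne0$. Multiply the relation by $x^c$ and apply $\Res$. Integration by parts removes all other terms, and leaves $L_c\tilde t=0$. We scale $L_c$ to an operator $L=\sum_il_i(j)E^i$ over $\Z$ which is non-zero modulo $p$.

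Let $\rho$ be the largest index with $l_\rho\not\equiv0$ mod $p$. The shifts of $l_\rho$ are not zero divisors in $R[j]$, and we invert them. The relation $E^iL=0$ expresses $E^{\rho+i}$ by lower powers of $E$, plus $p$ times boundedly many higher powers. A bounded number of these substitutions reduces any operator of bounded order to one of order less than $\rho$, plus $p$ times an operator of bounded order. We start from $E^\rho$ and repeat this $n$ times, after which the second part vanishes. Clearing denominators on the left, we obtain a left multiple of $L$ over $R[j]$ of order $\rho$. Its leading coefficient is a product of boundedly many shifts of $l_\rho$, and so it is non-zero modulo $p$. If $\rho=0$, we multiply on the left by $E$.
\end{proof}

\begin{lem}\label{param}
Let $m\le(p-1)/2$. There are a bounded integer $b$ and linear forms $\lambda_0,\ldots,\lambda_m$ on $R^b$ with the following properties.
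\begin{enumerate}
\item[$(1)$] There is $v\in R^b$ such that $t_j=\lambda_j(v)$ for $0\le j\le m$.
\item[$(2)$] Any one $\lambda_j$, and for $u\in\F_p^\times$ the form $\Lambda_u=\sum_{j\le m}\omega(u)^j\lambda_j$, can be computed in time $m^{1/2}(\log p)^{O(1)}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $v$ consist of $t_0,\ldots,t_{\rho-1}$ and of those $t_{j+\rho}$, $0\le j\le m$, for which $Q_\rho(j)\equiv0$ mod $p$. There are boundedly many such $j$, and we find them by factoring $Q_\rho$. The recurrence then defines the $\lambda_j$. For every other $j$, the step $j\to j+1$ multiplies the vector
\[
\Big(\omega(u)^j\lambda_j,\ldots,\omega(u)^j\lambda_{j+\rho-1},\ \sum_{i<j}\omega(u)^i\lambda_i\Big)
\]
by $Q_\rho(j)^{-1}$ times a matrix over $R[j]$ of bounded size and degree. The product of at most $m$ consecutive values of such a matrix, or of $Q_\rho$, takes $m^{1/2}(\log m)^{O(1)}$ operations in $R$ by the baby-step giant-step method \cite{CC,BGS}.
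\end{proof}

\subsection{Algorithm}\label{alg}
Put $m=(p-1)/N$. We call an exponent $k_i$ \emph{free} if it is not a multiple of $m$. If no exponent is free, we use Theorem \ref{small}. Otherwise we may assume that
\[
k_1=k_1^0+j_0,\qquad m\mid k_1^0,\quad0<j_0<m .
\]
Put
\[
c_j=S\big(f,(k_1^0+j,k_2,\ldots,k_r)\big),\qquad
J_j=\sum_{y\in\F_p^\times}\omega(y)^{-j}\omega(1+y)^m,\qquad t_j=J_j^nc_j .
\]
Our goal is $c_{j_0}$. The sequence $t_j$ has the form \eqref{tj} in the variables $(x,y_1,\ldots,y_n)$, with $f_1(x)/(y_1\cdots y_n)$ raised to the $j$-th power. So Lemma \ref{param} applies to it. The key fact is the following.

\begin{prop}\label{key}
\begin{enumerate}
\item[$(1)$] $J_j$ is a unit for $0\le j\le m$.
\item[$(2)$] Let $u\in\F_p^\times$, put $Y=y_1\cdots y_{n-1}$, and define
\begin{align*}
f^u&=(f_1,\ldots,f_r,\ 1+y_1,\ldots,1+y_{n-1},\ Y+uf_1,\ Y),\\
k^0&=(k_1^0,k_2,\ldots,k_r,\ m,\ldots,m,\ m,\ -m).
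\end{align*}
Then
\[
\sum_{j=0}^mt_j\,\omega(u)^j\equiv(p-1)\,S(f^u,k^0)\pmod{p^n}.
\]
The tuple $k^0$ has one free exponent fewer than $k$.
\end{enumerate}
\end{prop}
\begin{proof}
Expanding $(1+y)^m$ gives the classical congruence $J_j\equiv-\binom mj$ mod $p$ for $0\le j\le p-2$. This proves (1). It also shows that $t_j\equiv0$ mod $p^n$ for $m<j\le p-2$, so we may extend the sum in (2) to $j\le p-2$. By the orthogonality of characters, the extended sum equals
\[
(p-1)\sum_{y_1\cdots y_n=uf_1(x)}\omega(f_1(x))^{k_1^0}\prod_{i\ge2}\omega(f_i(x))^{k_i}\prod_{l=1}^n\omega(1+y_l)^m .
\]
Now substitute $1+y_n=(Y+uf_1(x))/Y$.
\end{proof}

\noindent{\bf Step 1}. Compute the recurrence of Lemma \ref{rec} for $t_j$, and the form $\lambda_{j_0}$ of Lemma \ref{param}.

\medskip
\noindent{\bf Step 2}. Choose $u\in\F_p^\times$ at random. Compute the form $\Lambda_u$. Compute $S(f^u,k^0)$ by a recursive call. By Proposition \ref{key} this gives the value $\Lambda_u(v)$ at the unknown vector $v$.

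\medskip
\noindent{\bf Step 3}. Repeat Step 2 until $\lambda_{j_0}$ is an $R$-linear combination of the forms $\Lambda_u$ found so far. The same combination of the values $\Lambda_u(v)$ is $t_{j_0}=J_{j_0}^nc_{j_0}$.

\medskip
\noindent{\bf Step 4}. Run Steps 1--3 with no variables $x$ and with $r=1$, $f_1=1$, so that $c_j=1$. The recursive calls now have no free exponent, and the result is the unit $J_{j_0}^n$. Output $c_{j_0}=t_{j_0}/J_{j_0}^n$.

\subsection{Bit complexity}
The output is correct whenever the algorithm stops. We bound the number of repetitions in Step 3.

Suppose that $\lambda_{j_0}$ is not in the span of the forms found so far. Every submodule of a finite free $R$-module is the annihilator of its annihilator. So there is $v'\in R^b$ which is killed by all these forms, but not by $\lambda_{j_0}$. Then $\sum_{j\le m}\lambda_j(v')X^j$ is a non-zero polynomial over $R$. It is a power of $p$ times a polynomial of degree at most $m$ which is non-zero modulo $p$. Hence it vanishes at $\omega(u)$ for at most $m$ of the $p-1$ values of $u$. With probability at least $1-1/N\ge1/2$, the next form therefore satisfies $\Lambda_u(v')\ne0$ and enlarges the span. The module of linear forms has length $nb$, so the expected number of repetitions is at most $2nb$.

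The depth of the recursion is at most $r$. At each level the numbers of variables and of polynomials, and the degrees, grow by a bounded amount. So all of them remain bounded, and so does the expected total number of calls. A call without free exponents takes time $(N\log p)^{O(1)}$ by Theorem \ref{small}. The remaining work takes time $(p/N)^{1/2}(\log p)^{O(1)}$ by Lemma \ref{param}. This completes the proof of Theorem \ref{sums}, and hence of the Main result and Corollary \ref{cor-Dw}. \qed

\section{Appendix A : Divisors of $p-1$}
\begin{prop}\label{div}
Fix $0<\delta<1/2$, and let $0<\ve<\delta/2$. The primes $p$ such that $p-1$ has no prime factor in $[p^\ve,p^\delta]$ have upper relative density $O_\delta(\ve)$.
\end{prop}
\begin{proof}
Let $p\in[X^{1/2},X]$ be such a prime. Then $p$ has no prime factor below $X^{\delta/2}$, and $p-1$ has none in $[X^\ve,X^{\delta/2})$. By the upper bound sieve \cite[Theorem 2.2]{HR}, for large $X$ the number of such integers is
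\[
\ll_\delta X\prod_{q<X^\ve}\Big(1-\frac1q\Big)\prod_{X^\ve\le q<X^{\delta/2}}\Big(1-\frac2q\Big)\ll_\delta\frac{\ve X}{\log X}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-dens}]
Take $\delta=1/(4C)$ and $\ve<\delta/6$. Outside a set of primes of upper density $O_B(\ve)$, there is a divisor $N$ of $p-1$ in $[p^{3\ve},p^\delta]$. Trial division finds it. Then $\cT\le p^{1/4+o(1)}+p^{1/2-3\ve/2+o(1)}$.
\end{proof}

\section{Appendix B : A uniform stratification}
The following is standard. We include it because we need uniformity in $N$.

\begin{prop}\label{strat}
Let $\pi:X\to S$ be a morphism of separated schemes of finite type over $\Z$. There are an integer $A\ge1$ and a partition of $S[1/A]$ into finitely many reduced locally closed subschemes $S_\alpha$ with the following property. Let $N\geq1$, let $\ell$ be a prime, and put $\Lambda=\Z[\zeta_N,1/AN\ell]$. For every lisse $\Q_\ell$-sheaf $\cL$ on $X\otimes\Lambda$, the sheaves $R^i\pi_!\cL$ are lisse on each $S_\alpha\otimes\Lambda$.
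\end{prop}
\begin{proof}
Components of $S$ which do not dominate $\mathrm{Spec}\,\Z$ disappear when we enlarge $A$. By base change and Noetherian induction, it suffices to find one dense open stratum when $S$ is integral and dominates $\mathrm{Spec}\,\Z$. We may assume that $S$ is smooth over $\Z$ and that $X$ is reduced. We use induction on the dimension of the generic fiber, the case of an empty fiber being clear.

By Hironaka's theorem, a smooth dense open part of the generic fiber is the complement of a normal crossing divisor in a smooth projective variety. After shrinking $S$, this spreads out to an open $X^\circ\subset X$ which is the complement of a relative normal crossing divisor in a smooth projective $S$-scheme. The scheme $S\otimes\Lambda$ is regular and its generic points have characteristic zero. So $\cL$ is tame along the divisor \cite[XIII, 2.3]{SGA1}, and the $R^i\pi_!(\cL|_{X^\circ})$ are lisse \cite[4.7.1]{K1}. The induction hypothesis applies to $X\setminus X^\circ$, and the long exact sequence finishes the proof.
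\end{proof}

\end{document}
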